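\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\m}{\mathfrak m}
\newcommand{\g}{\mathfrak g}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Kur}{Kur}
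\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title[Kuranishi spaces and critical loci]{Kuranishi spaces of non-K\"ahler Calabi--Yau threefolds and critical loci}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Bogomolov--Tian--Todorov theorem fails without a hypothesis of K\"ahler type. We show what replaces it in dimension three. Every compact complex threefold with trivial canonical bundle has at least $b_3/2-1$ moduli. If $H^1(\cO)=0$, its Kuranishi space is the relative critical locus of one holomorphic function, and it is an ordinary critical locus when $b_3=2$. Our main theorem is a converse: every critical locus of an algebraic function over $\Qbar$ is the Kuranishi space of a simply connected threefold with trivial canonical bundle and $b_3=2$. As an application, a finite local $\Qbar$-algebra is the Kuranishi algebra of a Calabi--Yau threefold if and only if it is a Milnor algebra.
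\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Vakil \cite{Vak06} proved that every singularity of finite type over $\Z$ occurs, up to a smooth factor, in the deformation space of a projective surface. Manifolds with trivial canonical bundle are the classical exception to this ``Murphy's law''. We write $\Kur(X)$ for the Kuranishi space of $X$, regarded as a possibly non-reduced analytic germ.

\begin{thm}[Bogomolov--Tian--Todorov \cite{Tia87,Tod89}]\label{thm-BTT}
If $X$ is a compact K\"ahler manifold with trivial canonical bundle, then $\Kur(X)$ is smooth.
\end{thm}

Much work has gone into weakening the K\"ahler hypothesis; see \cite{Got04,Pop19,PSU,Man22}. Wan and Xia recently derived a criterion from a refinement of the Kodaira principle. It involves only some of the differentials $d_r^{p,q}$ of the Fr\"olicher spectral sequence, and in dimension three it reads as follows.

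\begin{thm}[{\cite[Theorem~1.5]{WX25}}]\label{thm-WX}
Let $X$ be a compact complex threefold with trivial canonical bundle. If $d_r^{2,1}=0$ and $d_r^{1-i,2+i}=0$ for all $r>i\ge0$, then $\Kur(X)$ is smooth.
\end{thm}

Some hypothesis is needed, and three is the first dimension in which this is so. Obstructed complex parallelisable manifolds were found by Nakamura \cite{Nak75} and Rollenske \cite{Rol11}. Ghys computed the Kuranishi space in the semisimple case of dimension three.

\begin{thm}[{\cite{Ghy95}}]\label{thm-Ghys}
Let $\Gamma\subset\SL_2(\C)$ be a torsion-free cocompact lattice. Then $\Kur(\SL_2(\C)/\Gamma)$ is the germ of $\operatorname{Hom}(\Gamma,\SL_2(\C))$ at the trivial representation.
\end{thm}

These results leave open what the Kuranishi space looks like when the criteria fail, and whether an infinite fundamental group is responsible for the obstructions. This paper has three aims.

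\smallskip\noindent
(1) We describe the Kuranishi space with no assumption on the Fr\"olicher spectral sequence.

\smallskip\noindent
(2) We show that, when $b_3=2$, every algebraic singularity allowed by this description occurs, and that it occurs for a simply connected threefold.

\smallskip\noindent
(3) We deduce a complete list of the zero-dimensional Kuranishi spaces defined over $\Qbar$.

\medskip

By a \emph{Calabi--Yau threefold} we mean a compact connected complex threefold $X$ with trivial canonical bundle and $H^1(X,\cO_X)=0$. It need not be K\"ahler. Let $F^\bullet$ be the Hodge filtration of the complex $A^\bullet(X)$ of smooth forms, and put
\[
m(X)=\dim\ker\bigl(H^3(F^2A^\bullet(X))\to H^3(X,\C)\bigr).
\]
This number vanishes exactly when the second condition of Theorem~\ref{thm-WX} holds.

\begin{thm}\label{thm-A}
Let $X$ be a compact connected complex threefold with trivial canonical bundle. Put $g=b_3(X)/2$ and $m=m(X)$. There is a convergent power series $\Psi(x_1,\dots,x_{g-1},y_1,\dots,y_m)$, of order at least three, such that the germ
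\[
Z=\Bigl\{\frac{\p\Psi}{\p y_1}=\dots=\frac{\p\Psi}{\p y_m}=0\Bigr\}\subset(\C^{g-1}\times\C^m,0)
\]
is a closed subspace of $\Kur(X)$. In particular,
\[
\dim\Kur(X)\ge \tfrac12 b_3(X)-1 .
\]
If $H^1(X,\cO_X)=0$, then $\Kur(X)\cong Z$.
\end{thm}

In the K\"ahler case $m=0$, and $\Psi$ is essentially the prepotential of Bryant and Griffiths \cite{BG83}. Our proof uses the Lagrangian cone of decomposable three-forms, which also underlies Hitchin's approach \cite{Hit00}.

For a Calabi--Yau threefold with $b_3=2$ there are no variables $x_i$. The Kuranishi space is then the \emph{critical locus} $\Crit(\Psi)$, the subspace defined by all partial derivatives of $\Psi$. The main result of the paper is the following converse.

\begin{thm}\label{thm-B}
Let $f$ be a regular function on a smooth variety over $\Qbar$, and let $p$ be a critical $\Qbar$-point of $f$. There is a simply connected Calabi--Yau threefold $Y$ with $b_3(Y)=2$ and
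\[
\Kur(Y)\cong(\Crit(f),p).
\]
\end{thm}

The critical point need not be isolated, and the isomorphism involves no smooth factor. We know of no earlier example of a simply connected threefold with trivial canonical bundle and obstructed deformations.

A \emph{Milnor algebra} is a finite-dimensional algebra $\C\{y\}/(\p f/\p y_1,\dots,\p f/\p y_n)$. The two theorems together give a classification.

\begin{cor}\label{cor-rigid}
For a finite local $\Qbar$-algebra $A$, the following are equivalent:
\begin{itemize}
\item[(i)] $A\otimes_{\Qbar}\C$ is the local ring of $\Kur(X)$ for some Calabi--Yau threefold $X$;
\item[(ii)] the same holds with $X$ simply connected;
\item[(iii)] $A\otimes_{\Qbar}\C$ is a Milnor algebra.
\end{itemize}
\end{cor}

Morrow and Kodaira asked whether a rigid compact complex manifold is infinitesimally rigid, and Bauer and Pignatelli \cite{BP21} gave the first counterexamples. Corollary~\ref{cor-rigid} gives counterexamples with trivial canonical bundle and with prescribed local ring. We also obtain Murphy's law up to retraction, in the sense of Jelisiejew \cite{Jel20}.

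\begin{cor}\label{cor-retract}
The analytic germ of any scheme of finite type over $\Qbar$ at a $\Qbar$-point is a retract of the Kuranishi space of a simply connected Calabi--Yau threefold.
\end{cor}

The threefold $Y$ is a crepant resolution of a quotient of $\PGL_2(\C)$ by an action $g\mapsto\gamma g\rho(\gamma)^{-1}$. Such actions come from Ghys \cite{Ghy95}, and Jamin \cite{Jam21} studied their deformations for general admissible $\rho$. The idea of allowing fixed points and resolving them, so as to obtain simply connected threefolds, is due to Fine and Panov \cite{FP10}. We control properness by contracting maps, following Gu\'eritaud and Kassel \cite{GK17}.

The representation $\rho$ has to be constructed. Kapovich and Millson \cite{KM17} proved a universality theorem for representations of three-manifold groups. Their theorem does not provide oriented manifolds. For closed oriented manifolds, the moduli of flat connections are locally critical loci \cite{PTVV,BBJ19}, so universality has to take a different form. Theorem~\ref{thm-rep} below supplies it. Its proof follows the pattern, going back to Bloch and Dupont--Sah \cite{DS82}, by which a relation in $K_2$ produces a three-cycle. Our relation comes from the identity $df=\sum_i(\p f/\p y_i)\,dy_i$, by way of cdh descent \cite{CHW08}.

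Two questions remain open here. We do not realize the relative critical loci with $b_3>2$, which by Theorem~\ref{thm-A} would be needed for Murphy's law in Vakil's original form. We also do not know whether $\Psi$ can always be taken algebraic.

Section~\ref{sec-pot} contains the proof of Theorem~\ref{thm-A}. In Section~\ref{sec-rep} we realize critical loci by representations of three-orbifold groups, and in Section~\ref{sec-hyp} we make the orbifolds hyperbolic. In Section~\ref{sec-CY} we construct $Y$, prove Theorem~\ref{thm-B} and the corollaries, and give examples. Throughout we use Artin's approximation theorem \cite{Art68}: analytic germs with isomorphic completed local rings are isomorphic. To identify a Kuranishi space it therefore suffices to find a hull of the deformation functor.

\section{The Kuranishi potential}\label{sec-pot}

In this section $X$ is a compact connected complex threefold with a nowhere vanishing holomorphic three-form $\Omega$. We construct the function $\Psi$ and prove Theorem~\ref{thm-A}.

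\subsection{An isotropic splitting}

Put
\[
T^k=F^2A^k(X),\qquad Q^k=A^{0,k}(X)\oplus A^{1,k-1}(X).
\]
We identify $Q^\bullet$ with the quotient complex $A^\bullet/T^\bullet$. We write $d_Q$ for its differential and $a_Q$ for the $Q$-component of a form $a$. Both $T^\bullet$ and $Q^\bullet$ are elliptic complexes.

The pairing $\la a,b\ra=\int_Xa\wedge b$ on $A^3$ is skew, and $T^3$ and $Q^3$ are isotropic. By Serre duality and the five lemma, it pairs $H^3(T^\bullet)$ perfectly with $H^3(Q^\bullet)$. The two arrows of the exact sequence
\[
H^3(T^\bullet)\longrightarrow H^3(X,\C)\longrightarrow H^3(Q^\bullet)
\]
are transposes of each other. Hence the image of the first is Lagrangian, of dimension $g$. It contains $[\Omega]$, which is nonzero since $\la\Omega,\overline\Omega\ra\ne0$. Choose closed forms
\[
a_0=\Omega,\ a_1,\dots,a_{g-1},\ b_1,\dots,b_m\in T^3
\]
representing a basis of $H^3(T^\bullet)$, with the $b_j$ exact in $A^\bullet$.

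\begin{lemma}\label{lem-S}
There are pseudodifferential operators $S\colon Q^3\to A^3$ and $K\colon Q^4\to A^4$ of order zero, and smooth four-forms $\eta_j$, such that for all $q,q'\in Q^3$
\[
(Sq)_Q=q,\qquad \la Sq,Sq'\ra=0,\qquad dSq=K(d_Qq)+\sum_j\la b_j,q\ra\eta_j .
\]
\end{lemma}

\begin{proof}
Choose closed three-forms $z_0,\dots,z_{g-1}$ with $\la a_i,z_j\ra=\delta_{ij}$ and $\la z_i,z_j\ra=0$. Choose $d_Q$-closed $w_1,\dots,w_m\in Q^3$ with $\la a_i,w_j\ra=0$ and $\la b_i,w_j\ra=\delta_{ij}$. The $(z_i)_Q$ and the $w_j$ represent the dual basis of $H^3(Q^\bullet)$.

Let $h$ be the Hodge homotopy of $Q^\bullet$. It has order $-1$, and $d_Qh$ is the identity on $d_Q$-exact elements. For $q\in Q^3$ put $q^c=q-hd_Qq$, which is $d_Q$-closed, and define
\[
\sigma(q)=dh\Bigl(q^c-\sum_i\la a_i,q^c\ra(z_i)_Q-\sum_j\la b_j,q^c\ra w_j\Bigr)+\sum_i\la a_i,q^c\ra z_i .
\]
The image of $\sigma$ lies in $dA^2+\sum\C z_i$, which is an isotropic space of closed forms. The element in parentheses is $d_Q$-exact, so
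\[
p(q):=\sigma(q)_Q=q^c-\sum_j\la b_j,q^c\ra w_j ,
\]
and $p^2=p$. The operator $L_0=\sigma p-p$ takes values in $T^3$ and satisfies $L_0p=L_0$. Isotropy gives $\la L_0q,pq'\ra=\la L_0q',pq\ra$. Therefore
\[
\la Lq,q'\ra:=\la L_0q,q'\ra+\la L_0q',q\ra-\la L_0q,pq'\ra
\]
is symmetric in $q$ and $q'$. It defines an operator $L\colon Q^3\to T^3$ of order zero with $Lp=L_0$.

Put $S=1+L$. The symmetry of $L$ says that the image of $S$ is isotropic. Since $Sp=\sigma p$ has closed values,
\[
dSq=dS(q-pq)=dS\Bigl(hd_Qq-\sum_j\la b_j,hd_Qq\ra w_j\Bigr)+\sum_j\la b_j,q\ra\,dSw_j .
\]
This has the required form.
\end{proof}

\subsection{Construction of the potential}

The decomposable three-forms near $\Omega$ are the forms $\Phi=\lambda e^{i_\phi}\Omega$, where $\lambda$ is a function near $1$ and $\phi\in A^{0,1}(X,T^{1,0})$ is small. We use the identity
\begin{equation}\label{eq-conj}
e^{-i_\phi}\,d\,e^{i_\phi}=d+[\p,i_\phi]+i_{\bar\p\phi-\frac12[\phi,\phi]}
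\end{equation}
of \cite[Theorem~3.4]{LRY15}. It shows that
\begin{equation}\label{eq-noether}
e^{-i_\phi}d\Phi\in A^{3,1}\oplus A^{2,2}=T^4 .
\end{equation}
It also shows that $d\Phi=0$ if and only if $\phi$ is integrable and $\Phi$ is holomorphic for the complex structure $\phi$.

The component $\alpha=\lambda(\Omega+i_\phi\Omega)\in T^3$ determines $\Phi$. So $\Phi=\alpha+\beta(\alpha)$, where $\beta\colon T^3\to Q^3$ is a pointwise holomorphic map, defined near $\Omega$ and vanishing there to second order. At each point of $X$, a tangent vector to the cone of decomposable forms at $\theta_1\wedge\theta_2\wedge\theta_3$ is a sum of terms $\theta_i\wedge\theta_j\wedge\eta$. The wedge product of two such vectors is zero.

Let $U\subset T^3$ be the space of forms $t=\sum_{i\ge1}x_ia_i+\sum_jy_jb_j$. By the implicit function theorem in the Sobolev space $H^5$, the equation
\[
\alpha(t)=\Omega+t+L\beta(\alpha(t))
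\]
has a unique solution near $\Omega$, holomorphic in $t$. Its Taylor coefficients are smooth forms. Put $\beta_t=\beta(\alpha(t))=O(|t|^2)$. Then
\[
\Phi(t)=\alpha(t)+\beta_t=\Omega+t+S\beta_t
\]
is a family of decomposable forms.

\begin{prop}\label{prop-pot}
There is a convergent power series $\Psi$ on $U$, of order at least three, with $\p\Psi/\p y_j=\la b_j,\Phi(t)\ra$. For a local Artin $\C$-algebra $A$ and $t\in U\otimes\m_A$, the form $\Phi(t)$ is closed if and only if $\p\Psi/\p y_j(t)=0$ for all $j$.
\end{prop}

\begin{proof}
Let $t_i$ be the coordinates of $U$ and $e_i$ the corresponding basis. The tangent spaces of the cone, the space $T^3$ and the image of $S$ are all isotropic. Hence
\[
0=\la\p_i\Phi,\p_j\Phi\ra=\p_j\la e_i,\beta_t\ra-\p_i\la e_j,\beta_t\ra .
\]
So there is $\Psi$, of order at least three, with $\p_i\Psi=\la e_i,\beta_t\ra=\la e_i,\Phi(t)\ra$.

If $\Phi(t)$ is closed, then $\la b_j,\Phi(t)\ra=0$ because $b_j$ is exact. For the converse, \eqref{eq-noether} gives
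\[
d_Q\beta_t=(d\Phi)_Q=\bigl((1-e^{-i_\phi})d\Phi\bigr)_Q=:\Xi_t(d\Phi),
\]
where $\Xi_t$ is a pointwise linear operator with $\Xi_0=0$. Since $d\Phi=dS\beta_t$, Lemma~\ref{lem-S} yields
\[
(1-K\Xi_t)\,d\Phi(t)=\sum_j\frac{\p\Psi}{\p y_j}(t)\,\eta_j .
\]
The operator on the left is invertible over $A$.
\end{proof}

\subsection{Comparison with the Kuranishi space}

\begin{proof}[Proof of Theorem~\ref{thm-A}]
By Proposition~\ref{prop-pot}, $\Phi(t)$ defines a formal deformation of $X$ over $Z$. The tangent space of $Z$ is $U\cong H^3(T^\bullet)/\C\Omega$. The exact sequence
\begin{equation}\label{eq-KS}
H^{3,0}_{\bar\p}\longrightarrow H^3(T^\bullet)\longrightarrow H^{2,1}_{\bar\p}\xrightarrow{\ d_1^{2,1}\ }H^{3,1}_{\bar\p}
\end{equation}
shows that the Kodaira--Spencer map $U\to H^1(X,T^{1,0})\cong H^{2,1}_{\bar\p}$ is injective. So there is a formal closed embedding $Z\to\Kur(X)$, and by Artin approximation an analytic one. As $Z$ is cut out by $m$ equations in $\C^{g-1+m}$, its dimension is at least $g-1$.

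Now assume $H^1(X,\cO_X)=0$. Then $H^{3,1}_{\bar\p}=0$, so the Kodaira--Spencer map is bijective. It remains to prove versality. Let $A'\to A$ be a small extension with kernel $J$. Take $t\in Z(A)$, and an integrable $\phi'$ over $A'$ lifting the Beltrami differential of $\Phi(t)$. The obstruction to lifting the volume form lies in $H^{3,1}_{\bar\p}\otimes J=0$. So there is a closed form $\Phi'=\lambda'e^{i_{\phi'}}\Omega$ lifting $\Phi(t)$.

Choose any lift $t'\in U\otimes\m_{A'}$ of $t$. The forms $\Phi'$ and $\Phi(t')$ are decomposable and agree modulo $J$, so their difference lies in $T^3\otimes J$. Hence
\[
\frac{\p\Psi}{\p y_j}(t')=\la b_j,\Phi(t')\ra=\la b_j,\Phi'\ra=0 .
\]
Thus $t'\in Z(A')$ and $\Phi(t')$ is closed. Since $T^2=A^{2,0}$, we can write
\[
\Phi'-\Phi(t')=u+c\,\Omega+d\,i_\xi\Omega,\qquad u\in U\otimes J,\quad c\in J,\quad \xi\in A^0(X,T^{1,0})\otimes J .
\]
So $\Phi'$ differs from $\Phi(t'+u)$ by a constant factor and an infinitesimal diffeomorphism, both trivial modulo $J$. The deformation $\phi'$ is therefore induced by $t'+u\in Z(A')$.
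\end{proof}

By duality, $m$ is also the dimension of the kernel of $H^4(T^\bullet)\to H^4(X,\C)$. By \cite[Lemma~2.4]{WX25}, this kernel vanishes exactly under the second hypothesis of Theorem~\ref{thm-WX}. In that case $Z$ is smooth. If also $d_1^{2,1}=0$, then $Z=\Kur(X)$ by \eqref{eq-KS}. This recovers Theorem~\ref{thm-WX}.

\section{Critical loci and three-orbifold groups}\label{sec-rep}

In this section we realize a critical locus as the deformation space of a representation. We first normalize the function in Theorem~\ref{thm-B}. Choose \'etale coordinates $(y,z)$ at $p$ in which the Hessian of $f$ is a nondegenerate form in $z$ alone. Restricting $f$ to the smooth subvariety $\{\p f/\p z=0\}$ does not change $\Crit(f)$ near $p$, and it makes the Hessian vanish.

We may therefore work in the following setting. Let $k\subset\C$ be a number field containing $\sqrt{-1}$. Let $(P,\m)$ be the local ring of a smooth $k$-variety at a $k$-point, with regular parameters $y_1,\dots,y_n$, and let $f\in\m^3$. Put
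\[
f_i=\p f/\p y_i,\qquad I=(f_1,\dots,f_n)\subset\m^2,\qquad R=P/I,\qquad R'=P/\m I,\qquad N=I/\m I .
\]
Write $\widehat R_\C=\C[[y]]/(f_1,\dots,f_n)$, $G=\PGL_2$ and $\g=\mathfrak{sl}_2(\C)$.

A trivalent graph $\Theta$ in a closed oriented three-manifold defines an orbifold, with isotropy $\Z/2$ along the edges and $(\Z/2)^2$ at the vertices. We denote its orbifold fundamental group by $\pi(\Theta)$. A \emph{theta graph} consists of two vertices joined by three edges. Deformations of a representation are taken up to conjugation by elements that reduce to the identity.

\begin{thm}\label{thm-rep}
There are a nonempty finite disjoint union $\Theta\subset S^3$ of theta graphs and a representation $\rho\colon\pi(\Theta)\to G(\C)$, injective on every vertex group, whose deformation functor has hull $\widehat R_\C$.
\end{thm}

\subsection{A relation in $K_2$}

We recall some results of Corti\~nas, Haesemeyer and Weibel, for rings essentially of finite type over $\Q$. For a presheaf of spectra $E$, let $\cF_E$ be the homotopy fibre of $E\to\HH_{cdh}(-,E)$. Let $HC$ be cyclic homology over $\Q$.

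By \cite[Theorem~1.6]{CHW08} there is a natural isomorphism $\pi_2\cF_K\cong\pi_1\cF_{HC}$. The Hodge decomposition of $HC$ passes to $\cF_{HC}$. By \cite[Proposition~2.1 and Theorem~2.2]{CHW08}, the weight one summand $\cF^{(1)}(B)$ of $\pi_1\cF_{HC}(B)$ fits into a natural exact sequence
\begin{equation}\label{eq-cdh}
HC_2^{(1)}(B)\longrightarrow\HH^0_{cdh}(B,\cO\to\Omega^1)\longrightarrow\cF^{(1)}(B)\longrightarrow HC_1(B)=\Omega^1_B/dB .
\end{equation}
Finally, $\cF_K$ and $\cF_{HC}$ vanish on regular rings, and cdh cohomology is insensitive to nilpotents.

\begin{lemma}\label{lem-K2}
We have $\sum_i\{1+f_i,1+y_i\}=0$ in $K_2(R')$.
\end{lemma}

\begin{proof}
Consider $B=\Q[a,b]_{(a,b)}/(a^2,ab)$. The map $B\to B_0=\Q[b]_{(b)}$ is a split surjection onto a regular ring, with nilpotent kernel. Hence
\[
\pi_2\cF_K(B)=\ker\bigl(K_2(B)\to K_2(B_0)\bigr),\qquad
\pi_1\cF_{HC}(B)=\ker\bigl(\Omega^1_B/dB\to\Omega^1_{B_0}/dB_0\bigr).
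\]
The second group has weight one and is spanned over $\Q$ by $a\,db$. The symbol $\{1+a,1+b\}$ lies in the first group. It therefore corresponds to $c\,a\,db$ for some $c\in\Q$.

In $R'$ we have $f_i^2=f_iy_i=0$, so there are homomorphisms $B\to R'$ with $a\mapsto f_i$ and $b\mapsto y_i$. Adding the images of our class, we obtain $\tau\in\cF^{(1)}(R')$. Its image in $K_2(R')$ is the sum in the statement. Its image in $\Omega^1_{R'}/dR'$ is
\[
c\sum_if_i\,dy_i=c\,df=0 .
\]
Here we used that $k$ is algebraic over $\Q$.

To conclude that $\tau=0$, we show that the first arrow of \eqref{eq-cdh} is onto for $R'$. By resolution of singularities, $\operatorname{Spec}R'$ has a proper cdh cover by a regular scheme. An element of $\HH^0_{cdh}(R',\cO\to\Omega^1)$ gives a function on this cover with zero differential. On each connected component, this function is algebraic over $\Q$. After subtracting an element of $k$, it vanishes on the closed fibre. Every component meets the closed fibre, so the function is then zero. Thus $\HH^0_{cdh}(R',\cO\to\Omega^1)=k$, and this group is the image of $HC_2^{(1)}(k)$.
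\end{proof}

\subsection{Characteristic numbers}

The group $G(R')$ is an extension of $G(R)$ by $\mathfrak{sl}_2(k)\otimes_kN$. Let
\[
o\in H^2\bigl(G(R),\mathfrak{sl}_2(k)\otimes_kN\bigr)
\]
be its class. Let $\p_j\colon R\to k$ be the derivation with $\p_jy_i=\delta_{ij}$. The logarithmic derivative along $\p_j$ is a cocycle, with class $\xi_j\in H^1(G(R),\mathfrak{sl}_2(k))$.

For a closed oriented three-orbifold $O$ and a homomorphism $\rho_R\colon\pi_1(O)\to G(R)$, put
\[
c_j(\rho_R)=\bigl\la\rho_R^*\tr(o\cup\xi_j),[O]\bigr\ra\in N .
\]
These numbers depend only on the image of $[O]$ in $H_3(G(R),\Q)$. Suppose that we replace a suborbifold of $O$ by another one with the same connected boundary, and that both have holonomy in one finite subgroup. The class then changes by an element coming from the rational $H_3$ of that subgroup, which is zero. So such a replacement does not change the $c_j$.

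\begin{lemma}\label{lem-M}
There are a closed connected oriented three-manifold $M$, a homomorphism $\rho_R\colon\pi_1(M)\to\SL_2(R)/\{\pm1\}\subset G(R)$ and an integer $e\ne0$ such that $c_j(\rho_R)=ef_j$ for all $j$.
\end{lemma}

\begin{proof}
Put $\delta(u)=\diag(u,u^{-1})$. The commuting pair $\delta(u),\delta(v)$ defines the class of a torus in $H_2(\SL(R'),\Z)=K_2(R')$. This class is $2\{u,v\}$, by \cite[Lemma~8.3]{Mil71}. For a local ring with infinite residue field, $H_2(\GL_2,\Z)\to H_2(\GL,\Z)$ is an isomorphism \cite[Theorem~3.25]{NS90}. By Lemma~\ref{lem-K2}, the tori defined by the pairs $\delta(1+f_i),\delta(1+y_i)$ therefore have total class zero in $H_2(G(R'),\Z)$.

In degree two, oriented bordism agrees with homology. So there are a compact connected oriented three-manifold $M_0$, with $n$ boundary tori, and a homomorphism $\pi_1(M_0)\to G(R')$ with the following property. On the $i$-th torus there is a basis $\mu_i,\lambda_i$ which, up to conjugation, is sent to $\delta(1+f_i),\delta(1+y_i)$.

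Attach solid tori in which the $\mu_i$ bound discs. Since $\delta(1+f_i)=1$ over $R$, we obtain a closed manifold $M$ and a homomorphism $\rho_R\colon\pi_1(M)\to G(R)$. Let $H=\diag(1,-1)$. The given lift over $M_0$ shows that $\rho_R^*o$ is supported in the solid tori, with value $f_iH$ on the $i$-th meridian disc. Also $\xi_j(\lambda_i)=\delta_{ij}H$. Hence $c_j(\rho_R)=\pm2f_j$, with a sign independent of $j$.

Finally, the determinant $\pi_1(M)\to R^\times/(R^\times)^2$ has finite image. We pass to the corresponding finite cover, which multiplies the $c_j$ by its degree.
\end{proof}

\subsection{Removing the extra deformations}

Let $A\subset R$ be a subring generated by finitely many units and their inverses. Let $E_2(A)$ be the group generated by the elementary matrices $e_{12}(a),e_{21}(a)$ with $a\in A$. Since $R$ is local, $\SL_2(R)=E_2(R)$ and $R$ is spanned by units. We can therefore choose $A$ so large that:
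\begin{itemize}
\item $A$ contains $1/2$, $\sqrt{-1}$ and the $y_i$, and $R$ is a localization of $A$;
\item $\Delta:=E_2(A)/\{\pm1\}$ contains $\rho_R(\pi_1M)$.
\end{itemize}
The group $\Delta$ acts irreducibly on $\g$ through the residue map. It contains the Klein four-group $V$ generated by $\delta(\sqrt{-1})$ and $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$.

\begin{lemma}\label{lem-Delta}
The group $\Delta$ is generated by finitely many conjugates of $V$, and $\xi_1,\dots,\xi_n$ form a basis of $H^1(\Delta,\g)$.
\end{lemma}

\begin{proof}
The ring $A$ is a finite module over the subring generated by the squares of its generators. Since $\delta(u)e_{12}(a)\delta(u)^{-1}=e_{12}(u^2a)$, the group $\Delta$ is finitely generated. Commutators with $\delta(\sqrt{-1})$ produce all elementary matrices. This proves the first claim.

A class in $H^1(\Delta,\g)$ gives a homomorphism $r\colon E_2(A)\to\SL_2(\C[\epsilon])$, with $\epsilon^2=0$, lifting the residue map. After conjugation, $r(\delta(2))$ is diagonal. The matrix $r(e_{12}(a))$ is unipotent, and $\Ad r(\delta(2))$ multiplies its logarithm by $4$. Hence
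\[
r(e_{12}(a))=e_{12}(\varphi(a)),\qquad\text{and similarly}\qquad r(e_{21}(a))=e_{21}(\psi(a)),
\]
for additive maps $\varphi,\psi\colon A\to\C[\epsilon]$. After a diagonal conjugation, $\varphi(1)=1$.

For $u\in A^\times$, the element $w(u)=e_{12}(u)e_{21}(-u^{-1})e_{12}(u)$ conjugates $\delta(2)$ to its inverse. So $r(w(u))$ is antidiagonal, which means that $\varphi(u)\psi(u^{-1})=1$. It follows that $r(\delta(u))=r(w(u)w(-1))=\delta(\varphi(u))$. Thus $\varphi$ is multiplicative on units. As the units span $A$, the map $\varphi$ is a ring homomorphism and $\psi=\varphi$.

The class of $r$ therefore comes from a derivation $A\to\C$. This derivation extends to $R$, so it is a linear combination of the $\p_j$. The $\xi_j$ are independent because $\tr(e_{12}(y_i)e_{21}(1))=2+y_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-rep}]
\textbf{Step 1: passing to $S^3$.}
Let $V_1,\dots,V_l$ be conjugates of $V$ that generate $\Delta$. Insert $l$ planar theta graphs into disjoint balls of $M$, and call their union $\Theta$. The orbifold group is $\pi_1(M)*V_1*\dots*V_l$. So $\rho_R$ extends to a surjection onto $\Delta$, with the same $c_j$.

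By the Lickorish--Wallace theorem, surgery on some framed link in $M$ gives $S^3$. Pushing a component of this link across an edge of $\Theta$ is an isotopy in $M$, and it multiplies the holonomy of the component by that of a meridian. The meridians of $\Theta$ generate $\Delta$. So we can arrange that every component has trivial holonomy. After the surgery, we have a graph $\Theta\subset S^3$ and a surjection $\rho_R\colon\pi(\Theta)\to\Delta$, with the same $c_j$. Its reduction $\rho\colon\pi(\Theta)\to G(\C)$ is injective on the vertex groups.

\smallskip\noindent
\textbf{Step 2: lowering $H^1$.}
Inflation embeds $H^1(\Delta,\g)$ in $H^1(\pi(\Theta),\g)$. Suppose that $\xi$ is a class outside the image. Its restriction to $\ker\rho_R$ is a nonzero equivariant homomorphism to $\g$. Its values form a subgroup that spans $\g$, by irreducibility. So there is $\gamma\in\ker\rho_R$ with $\tr(\xi(\gamma)^2)\ne0$.

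Represent $\gamma$ by a knot $K$ disjoint from $\Theta$. After crossing changes, $K$ is unknotted in $S^3$. Let $\mathcal H$ be the first cohomology, with coefficients in $\g$, of the orbifold exterior of $K$. The holonomy on the boundary torus is trivial. Evaluation on the meridian and on the longitude thus gives maps $\mu,\lambda\colon\mathcal H\to\g$. The cup product of two classes in $\mathcal H$ vanishes on the boundary, so
\[
\tr\bigl(\mu(\eta)\lambda(\eta')\bigr)=\tr\bigl(\lambda(\eta)\mu(\eta')\bigr)\qquad(\eta,\eta'\in\mathcal H).
\]
For $r\in\Z$, the $1/r$ surgery on $K$ gives $S^3$ again, with a new union of theta graphs. The surjection $\rho_R$ and the numbers $c_j$ persist, and the new first cohomology is $\ker(\mu+r\lambda)$.

Suppose that $\operatorname{rank}(\mu+r\lambda)\le\operatorname{rank}\mu$ for all $r\in\Z$. The pencil then has maximal rank at $r=0$, which forces $\lambda(\ker\mu)\subset\operatorname{im}\mu$. Since $\mu(\xi)=0$, we get $\lambda(\xi)=\mu(\eta)$ for some $\eta$. Then
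\[
\tr(\lambda(\xi)^2)=\tr\bigl(\lambda(\xi)\mu(\eta)\bigr)=\tr\bigl(\mu(\xi)\lambda(\eta)\bigr)=0,
\]
contrary to the choice of $\gamma$. So some surgery lowers the dimension of $H^1$. After finitely many steps, $\xi_1,\dots,\xi_n$ form a basis of $H^1(\pi(\Theta),\g)$.

\smallskip\noindent
\textbf{Step 3: the hull.}
The deformation $\rho_R$ induces a map from the hull of $\rho$ to $\widehat R_\C$. By Step~2 it is bijective on cotangent spaces. So the hull is $\C[[y]]/I'$ with $I'\subset\widehat I:=(f_1,\dots,f_n)$.

Suppose that $I'\ne\widehat I$. By Nakayama's lemma, there is a nonzero linear form $\chi$ on $\widehat I/\m\widehat I=N\otimes_k\C$ which vanishes on the image of $I'$. Let $I_\chi\subset\widehat I$ be the preimage of $\ker\chi$. Since $I'\subset I_\chi$, the representation $\rho_R$ lifts to $\C[[y]]/I_\chi$. The obstruction to this lift is $\chi_*\rho_R^*o\in H^2(\pi(\Theta),\g)$, which therefore vanishes. Hence
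\[
e\,\chi(f_j)=\chi(c_j(\rho_R))=0\qquad\text{for all }j .
\]
The $f_j$ span $N$, so $\chi=0$. This contradiction proves that $I'=\widehat I$.
\end{proof}

\section{Hyperbolic orbifolds and contracting maps}\label{sec-hyp}

In this section we enlarge $\Theta$ so that the orbifold becomes hyperbolic, and so large that $\rho$ admits a contracting equivariant map. The new edges have trivial holonomy.

\begin{thm}\label{thm-hyp}
Let $\Theta\subset S^3$ be a nonempty finite disjoint union of theta graphs, and let $\rho\colon\pi(\Theta)\to G(\C)$ be a representation. One can attach disjoint arcs to $\Theta$, with endpoints in the interiors of distinct edges, so that the resulting graph $\Theta^+$ has the following properties.
\begin{itemize}
\item[(i)] The orbifold $(S^3,\Theta^+)$ is hyperbolic, say equal to $\Gamma\backslash\HH^3$ with $\Gamma\subset G(\C)$.
\item[(ii)] Write $\rho$ also for the composite $\Gamma=\pi(\Theta^+)\to\pi(\Theta)\to G(\C)$, in which the first map kills the meridians of the arcs. There is a smooth map $u\colon\HH^3\to\HH^3$ with $u(\gamma x)=\rho(\gamma)u(x)$ and $\|du\|\le1/7$.
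\end{itemize}
\end{thm}

We use Thurston's Dehn filling theorem for orbifolds \cite{DM94}, \cite[Appendix~B]{BoP01}. Consider an oriented hyperbolic orbifold of finite volume, all of whose cusp sections are spheres with four cone points of order two. If the filling coefficients avoid a finite set at each cusp, the filled orbifold is hyperbolic. As all coefficients tend to infinity, the metrics converge on compact sets to the original one.

A primitive coefficient $(p,q)$ fills the cusp with a ball containing a rational tangle. The class of $(p,q)$ modulo $2$ decides which of the three pairings of the four ends this tangle realizes. The coefficient $(2p,2q)$ gives the same tangle with an edge of order two joining its two strands, so that the graph in the ball has the shape of the letter H.

\subsection{A hyperbolic mesh}

The symmetry group of the cubical tiling of $\R^3$ with vertex set $(2\Z)^3$ is generated by the reflections in the faces of the simplex $\sigma$ with vertices
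\[
v_0=(0,0,0),\quad v_1=(1,0,0),\quad v_2=(1,1,0),\quad v_3=(1,1,1).
\]
Its dihedral angles are $\pi/4$ along $v_0v_1$ and $v_2v_3$, $\pi/3$ along $v_0v_3$, and $\pi/2$ along the other edges. Change the angle along $v_1v_2$ to $\pi/4$. The Coxeter diagram becomes a cycle with labels $3,4,4,4$. This is the diagram of a hyperbolic simplex $\sigma'$ of finite volume, with ideal vertices $v_1$ and $v_2$ \cite[\S6.9]{Hum90}.

The orbit $\cN$ of the edge $v_1v_2$ is the union of the lines parallel to a coordinate axis whose two constant coordinates are integers of opposite parity. It is a connected four-valent graph, and it contains the dilated graph $3\cN$.

For an integer $\ell\ge1$, let $\Lambda_\ell$ be the group generated by the half-turns about the lines
\[
\{(t,\ 12\ell a,\ 12\ell b+6\ell):t\in\R\},\qquad a,b\in\Z,
\]
and their images under cyclic permutation of the coordinates. These lines are disjoint. The quotient $\R^3/\Lambda_\ell$ is $S^3$, with singular set the Borromean rings \cite[\S13.1]{Thu80}. The group $\Lambda_\ell$ preserves the tiling by copies of $\sigma$, and it preserves $\cN$ and $3\cN$. After rescaling by $1/12\ell$, we regard all these quotients as one Euclidean orbifold, carrying finer and finer tilings.

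Let $\cM_\ell\subset S^3$ be the image of the union of $\cN$ and the rotation axes. It is again a four-valent graph. Indeed, an axis meets $\cN$ only at vertices, where it is perpendicular to the four edges, and the half-turn identifies these edges in pairs.

Replace every copy of $\sigma$ by $\sigma'$. We obtain a complete hyperbolic orbifold $O_\ell$, whose underlying space is $S^3$ minus the vertices of $\cM_\ell$. Its singular set consists of the edges of $\cM_\ell$, each with cone angle $\pi$. Fix a face-preserving Lipschitz map $\sigma'\to\sigma$ that sends neighbourhoods of the ideal vertices to $v_1$ and $v_2$. Its copies fit together to a map
\[
c_\ell\colon O_\ell\longrightarrow S^3 .
\]
This map preserves each simplex, is constant near each cusp, and is $O(1/\ell)$-Lipschitz for the fixed Euclidean metric on $S^3$.

\subsection{Filling the cusps}

\begin{proof}[Proof of Theorem~\ref{thm-hyp}]
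\textbf{Step 1: placing $\Theta$ in the mesh.}
Isotope $\Theta$ into a Euclidean ball disjoint from the Borromean rings. Make it rectilinear, with T-shaped vertices. For large $\ell$, we move each segment to a nearby parallel line of $3\cN$. The parities of the coordinates on one segment determine those on the next. A short staircase, turning through the three coordinate directions in cyclic order, reverses these parities. By inserting such staircases we make all choices consistent. Thus a small isotopy takes $\Theta$ to a subgraph $\Theta_\ell$ of the image of $3\cN$.

Let $\mathcal C$ be the graph formed by the edges of $\cM_\ell$ not in $\Theta_\ell$. We claim that it is connected. Let $\cN'$ be the union of the lines of $\cN$ that are not in $3\cN$. The lines of $\cN$ whose constant coordinates are both $1$ modulo $3$ form a translate of $3\cN$. Every line of $\cN'$ is joined to this translate by a line of $\cN'$, so $\cN'$ is connected. Every edge of $\cM_\ell$ has an endpoint on the image of $\cN'$, because two consecutive vertices on a line cannot both have running coordinate divisible by $3$. This proves the claim.

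The vertices of $\mathcal C$ have valence $4$, $2$ or $1$. Those of valence $1$ are the trivalent vertices of $\Theta_\ell$. Pairing the edges at each four-valent vertex decomposes $\mathcal C$ into arcs and circles. Choose pairings with as few circles as possible. A circle would meet another arc or circle at a four-valent vertex, and changing the pairing there would merge the two. So there are no circles.

\smallskip\noindent
\textbf{Step 2: the fillings.}
We fill the cusps of $O_\ell$ as follows.
\begin{itemize}
\item At a vertex not on $\Theta_\ell$, use a rational tangle with the pairing just chosen.
\item At a vertex inside an edge of $\Theta_\ell$, use a rational tangle that joins the two ends of $\Theta_\ell$.
\item At a trivalent vertex of $\Theta_\ell$, use an H-shaped graph that pairs the end of $\mathcal C$ with a prescribed edge of $\Theta_\ell$. For the two vertices of a theta graph, prescribe two different edges.
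\end{itemize}
Each condition allows infinitely many coefficients. So we can choose them such that the filled orbifold is hyperbolic.

Its underlying space is $S^3$. Erase from its singular graph $\Theta^+$ the arcs that come from $\mathcal C$. In each filling ball there remains nothing, an unknotted arc, or a cone on three points. The remaining graph is thus equivalent to $\Theta_\ell$, by a homeomorphism supported in these balls. So $\Theta^+$ has the required form, and (i) holds.

\smallskip\noindent
\textbf{Step 3: the equivariant map.}
An equivariant map is the same as a section of the flat $\HH^3$-bundle with holonomy $\rho$. Finite subgroups of $G(\C)$ have nonempty convex fixed sets in $\HH^3$. Hence there is a Lipschitz section $u_0$ over $(S^3,\Theta)$ with two properties. On a ball around each vertex it is a constant point fixed by the vertex group. On a tube around each edge it takes values in the fixed set of the meridian.

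We choose $u_0$ before $\ell$. For large $\ell$, the isotopy of Step~1 takes place well inside these balls and tubes. So $u_0$ is also a section over $(S^3,\Theta_\ell)$, with the same Lipschitz constant.

The map $c_\ell$ moves points by $O(1/\ell)$. We can therefore form $u_0\circ c_\ell$ in each chart of a fixed finite cover of $S^3$. The result is an $O(1/\ell)$-Lipschitz section over $O_\ell$. Near each cusp it is a constant point fixed by the cusp group, so it extends as a constant over any of our fillings.

Fix $\ell$ so that the Lipschitz constant is at most $1/16$. Then take the filling coefficients so large that the two metrics are $2$-bi-Lipschitz on the compact set where the section varies. We obtain a $1/8$-Lipschitz equivariant map $\HH^3\to\HH^3$. Finally, average it over small balls with a smooth radial weight, using the centre of mass \cite{Kar77}. This preserves equivariance, makes the map smooth, and increases the Lipschitz constant by an arbitrarily small amount.
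\end{proof}

\section{Deformations of resolved quotients of $\PGL_2(\C)$}\label{sec-CY}

In this section we construct the threefold and compute its Kuranishi space. We write $G$ for $\PGL_2(\C)$. Take $\Theta$ and $\rho$ from Theorem~\ref{thm-rep}, and then $\Gamma$ and $u$ from Theorem~\ref{thm-hyp}.

The kernel of $\Gamma\to\pi(\Theta)$ is normally generated by involutions on which $\rho$ is trivial. They remain trivial in any infinitesimal deformation. So the deformation functor of $\rho\colon\Gamma\to G$ still has hull $\widehat R_\C$.

\subsection{The threefold}

Let $\Gamma$ act on $G$ by
\[
\gamma\cdot g=\gamma\,g\,\rho(\gamma)^{-1}.
\]
Following \cite{GK17}, send $g$ to the unique fixed point of the contraction $g\circ u$. This is a continuous, proper and equivariant map $G\to\HH^3$. So the action is properly discontinuous, and $X=\Gamma\backslash G$ is a compact complex space. Let $q\colon G\to X$ be the projection. The action preserves the bi-invariant holomorphic volume form.

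The stabilizer of $g\in G$ is a finite subgroup of $\Gamma$, hence trivial, $\Z/2$ or $(\Z/2)^2$. Near $g$ it acts by the adjoint representation. So $X$ is locally isomorphic to an open subset of $\C^3/V$, where $V$ acts by even sign changes. Its singular locus is a curve, whose normalization we denote by $C$.

\begin{lemma}\label{lem-rational}
Every component of $C$ is isomorphic to $\mathbb P^1$.
\end{lemma}

\begin{proof}
Let $s\in\Gamma$ be an involution with a fixed point in $G$. Then $\rho(s)\ne1$, so $s$ is a meridian of an edge of $\Theta^+$ contained in $\Theta$. Each edge of $\Theta$ was subdivided at most once, so this edge ends at a vertex of $\Theta$. Hence $s$ lies in a Klein four-group $\la s,s'\ra\subset\Gamma$ on which $\rho$ is injective.

Any two embeddings of the Klein four-group in $G$ are conjugate. So some $g_0\in G$ is fixed by both $s$ and $s'$. The fixed locus of $s$ is $Z_G(s)g_0$, where the centralizer is $Z_G(s)=\C^*\rtimes\la s'\ra$. The involution $s'$ preserves both components of this locus and acts on each by inversion.

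A component of $C$ is therefore a compact quotient of $\C^*$ by a group containing an inversion. This group contains no automorphisms other than multiplications and inversions. So the component is the quotient of an elliptic curve by $\pm1$.
\end{proof}

Let $\nu\colon Y\to X$ be the blow-up of the reduced singular locus. We describe it over $\C^3/V$, with coordinates $z_1,z_2,z_3$ on $\C^3$. Put $a_i=z_jz_k/z_i$ for $\{i,j,k\}=\{1,2,3\}$. The ideal of the singular locus is generated by $z_1z_2z_3$ and the $z_j^2z_k^2$. The blow-up is the smooth toric variety with four charts
\[
(a_1,a_2,a_3),\qquad(a_i^{-1},z_j^2,z_k^2)\quad(i=1,2,3).
\]
In each chart, $dz_1\wedge dz_2\wedge dz_3$ is a constant multiple of the standard volume form. Hence $Y$ is a compact complex manifold with trivial canonical bundle.

Locally there are three exceptional divisors $D_i$, the closures of $\{a_i=0\}$. Each is a conic bundle over the corresponding branch of $C$. The fibre of $\nu$ over the origin consists of three lines $D_j\cap D_k$ through one point.

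Put $\cT_X=(q_*T_G)^\Gamma$.

\begin{lemma}\label{lem-res}
We have $\nu_*T_Y=\cT_X$. The resulting map $H^i(X,\cT_X)\to H^i(Y,T_Y)$ is bijective for $i=1$ and injective for $i=2$.
\end{lemma}

\begin{proof}
Hartogs' theorem gives $\nu_*T_Y\subset\cT_X$. Locally $\cT_X$ is generated by the vector fields $z_i\p_{z_i}$ and $z_jz_k\p_{z_i}=a_iz_i\p_{z_i}$. These are regular in all four charts, so equality holds.

On the local toric model there is an exact sequence
\[
0\longrightarrow\cO^{3}\longrightarrow T_Y\longrightarrow\bigoplus_D\cO_D(D)\longrightarrow0,
\]
where $D$ runs over the six toric divisors. Quotient singularities are rational, so $R^i\nu_*\cO=0$ for $i>0$. The map $\nu$ is finite on the three divisors that are not exceptional. For the other three, $\cO_{D_i}(D_i)=K_{D_i}$ by adjunction. By relative duality, $R^1\nu_*K_{D_i}$ is the canonical sheaf of the corresponding branch of $C$.

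The maps $T_Y\to\cO_{D_i}(D_i)$ and these identifications are canonical, so they glue. Thus $R^1\nu_*T_Y$ is the direct image of $K_C$. It has no global sections, by Lemma~\ref{lem-rational}. The five-term exact sequence of the Leray spectral sequence gives the result.
\end{proof}

\begin{lemma}\label{lem-top}
The threefold $Y$ is simply connected, and $b_3(Y)=2$.
\end{lemma}

\begin{proof}
Since $S^3$ is simply connected, $\Gamma$ is generated by the meridians of $\Theta^+$. The meridian of an added arc is a product of two meridians of $\Theta$, taken at an endpoint. So $\Gamma$ is generated by involutions $s$ with $\rho(s)\ne1$.

The space $X$ is the quotient of the simply connected manifold $\SL_2(\C)$ by the group $\widehat\Gamma$ of all lifts of the transformations in $\Gamma$. For $s$ as above, the lifts of $s$ and of $\rho(s)$ have trace zero, so they are all conjugate in $\SL_2(\C)$. Hence both lifts of the transformation $s$ have fixed points. These lifts generate $\widehat\Gamma$.

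By Armstrong's theorem \cite{Arm68}, $\pi_1(X)$ is the quotient of $\widehat\Gamma$ by the subgroup generated by the elements with fixed points. So $\pi_1(X)=1$. A resolution of quotient singularities does not change the fundamental group \cite[Theorem~7.8]{Kol93}. Hence $\pi_1(Y)=1$.

Both $\Gamma$ and $G$ have the rational cohomology of $S^3$. The spectral sequence of the action therefore gives $b_3(X)\le2$. The fibres of $\nu$ are points or trees of rational curves, so $R^1\nu_*\Q=R^3\nu_*\Q=0$. The classes of the $D_i$ identify $R^2\nu_*\Q$ with the direct image of $\Q_C$. Indeed, their intersection matrix with the three lines has entries $1$ on the diagonal and $-1$ elsewhere, and it is invertible. Thus $b_3(Y)\le b_3(X)+b_1(C)\le2$. The volume form and its conjugate give equality.
\end{proof}

\subsection{A vanishing theorem}

The manifold $G$ is Stein and the stabilizers are finite. Trivializing $T_G$ by left-invariant vector fields, we obtain
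\begin{equation}\label{eq-group}
H^i(X,\cO_X)=H^i(\Gamma,\cO(G)),\qquad H^i(X,\cT_X)=H^i(\Gamma,\cO(G)\otimes\g),
\end{equation}
where $\Gamma$ acts on $\g$ by $\Ad\rho$. We show that in degree one only the constant functions contribute. For trivial $\rho$ this is due to Ghys \cite{Ghy95}; see also \cite{Jam21}. Our argument is a perturbation of the formula of Matsushima and Murakami \cite{MM63}.

Let $V_s=\operatorname{Sym}^{2s}\C^2$, and let $E$ be $\C$ or $\g$.

\begin{lemma}\label{lem-van}
Let $s\ge1$ be an integer. Let $\Gamma$ act on $V_s$ through the inclusion $\Gamma\subset G$, and on $W=V_s^*\otimes E$ through $\rho$. Then $H^*(\Gamma,V_s\otimes W)=0$.
\end{lemma}

\begin{proof}
By Selberg's lemma and the transfer, we may replace $\Gamma$ by a torsion-free subgroup of finite index. We then work on the closed manifold $\Gamma\backslash\HH^3$. A point of $\HH^3$ determines a Hermitian metric on each representation of $G$. So the identity map of $\HH^3$ and the map $u$ give metrics on the flat bundles associated with $V_s$ and $W$. The flat connection on their tensor product splits as $\nabla+\theta_1+\theta_2$. Here $\nabla$ is unitary, and $\theta_1,\theta_2$ are Hermitian and act on the first and second factor.

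Let $e_1,e_2,e_3$ be an orthonormal frame, and let $\varepsilon_a,\iota_a$ denote exterior and interior multiplication. Then $d+d^*=D+T_1+T_2$, where
\[
D=\sum_a(\varepsilon_a-\iota_a)\nabla_{e_a},\qquad T_j=\sum_a(\varepsilon_a+\iota_a)\,\theta_j(e_a).
\]
The tensor $\theta_1$ is parallel, and each $\varepsilon_a-\iota_a$ anticommutes with each $\varepsilon_b+\iota_b$. Hence $DT_1+T_1D=0$, and
\[
\|(D+T_1)\alpha\|^2=\|D\alpha\|^2+\|T_1\alpha\|^2 .
\]

A translation of length $t$ acts on $V_s$ with eigenvalues $e^{jt}$ for $-s\le j\le s$. So the $\theta_1(e_a)$ are, up to a common sign, the standard spin $s$ matrices $J_a$. The operators $\varepsilon_a+\iota_a$ are Hermitian, anticommute with each other and have square $1$. The exterior algebra is therefore a sum of two-dimensional spaces on which they act as the Pauli matrices $\sigma_a$, up to a common sign. The operator $\sum\sigma_a\otimes J_a$ has eigenvalues $s$ and $-(s+1)$. Hence $\|T_1\alpha\|\ge s\|\alpha\|$.

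The weights of $W$ are at most $s+1$, so $\|\theta_2(e_a)\|\le(s+1)\|du\|$. Therefore $\|T_2\|\le3(s+1)/7<s$. It follows that $d+d^*$ is injective, and the cohomology vanishes by Hodge theory.
\end{proof}

\begin{prop}\label{prop-coh}
The map $H^i(\Gamma,E)\to H^i(\Gamma,\cO(G)\otimes E)$ is injective for all $i$ and bijective for $i=1$.
\end{prop}

\begin{proof}
The space $\cO(G)$ contains $\bigoplus_{s\ge0}V_s\otimes V_s^*$ as a dense subspace, with $s$ running over the integers. Convolution with a class function on $\mathrm{SO}(3)\subset G$ acts on each summand by a scalar. It therefore commutes with $G\times G$. Convolution with the constant function $1$ is an equivariant projection $\Pi$ onto the constants. This proves injectivity.

Choose an approximate identity on $\mathrm{SO}(3)$ made of finite linear combinations of characters, each with integral $1$. Let $\Pi_j$ be the corresponding convolution operators. Then $\Pi_jh\to h$ for every $h\in\cO(G)$, and $\Pi_j-\Pi$ takes values in finitely many summands with $s\ge1$.

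Let $c$ be a one-cocycle with values in $\cO(G)\otimes E$. By Lemma~\ref{lem-van}, each $(\Pi_j-\Pi)c$ is a coboundary. As $\Gamma$ is finitely generated, the cocycles form a Fr\'echet space. The coboundaries are the continuous image of a Fr\'echet space. They have finite codimension, by \eqref{eq-group} and the compactness of $X$, so they form a closed subspace. In the limit, $c-\Pi c$ is a coboundary.
\end{proof}

\subsection{The Kuranishi space}

\begin{proof}[Proof of Theorem~\ref{thm-B}]
We have seen that $Y$ is simply connected, with trivial canonical bundle and $b_3(Y)=2$. The singularities of $X$ are rational and $\Gamma$ is generated by involutions. By Proposition~\ref{prop-coh},
\[
H^1(Y,\cO_Y)=H^1(X,\cO_X)=H^1(\Gamma,\C)=0 .
\]
So $Y$ is a Calabi--Yau threefold.

For a local Artin $\C$-algebra $A$, consider the maps
\begin{multline*}
H^1\bigl(\Gamma,\exp(\g\otimes\m_A)\bigr)\longrightarrow H^1\bigl(\Gamma,\exp(H^0(G,T_G)\otimes\m_A)\bigr)\\
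\longrightarrow H^1\bigl(X,\exp(\cT_X\otimes\m_A)\bigr)\longrightarrow H^1\bigl(Y,\exp(T_Y\otimes\m_A)\bigr).
\end{multline*}
The first comes from the inclusion of the left-invariant vector fields. The second is descent of equivariant torsors, which is possible because a finite group has trivial $H^1$ with values in a unipotent group. The third comes from the equality $\cT_X=\nu_*T_Y$. The source is the deformation functor of $\rho$, and the target is the deformation functor of $Y$.

For a small extension, the connecting map of the corresponding central extension gives each of these functors a complete obstruction theory in degree two. The three maps are compatible with these connecting maps. By \eqref{eq-group}, Proposition~\ref{prop-coh} and Lemma~\ref{lem-res}, the composite
\[
H^i(\Gamma,\g)\longrightarrow H^i(Y,T_Y)
\]
is bijective for $i=1$ and injective for $i=2$. A morphism of deformation functors that is surjective on tangent spaces and injective on complete obstruction spaces is smooth \cite[Chapter~3]{Man22}. Since ours is also bijective on tangent spaces, the two functors have the same hull, namely $\widehat R_\C$. By Artin approximation, $\Kur(Y)\cong(\Crit(f),p)$.
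\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-rigid}]
It is clear that (ii) implies (i). Assume (i). Then $\dim\Kur(X)=0$, so Theorem~\ref{thm-A} gives $b_3(X)=2$ and $\Kur(X)=\Crit(\Psi)$. This proves (iii).

Assume (iii). Write $A=\Qbar[y_1,\dots,y_n]/I$ with $\m^r\subset I\subset\m^2$. By the splitting lemma and a change of coordinates, $I\C\{y\}$ is the Jacobian ideal of a convergent series. Truncating this series in degree $r+1$ changes its derivatives by elements of $\m I\C\{y\}$. So we may take it to be a polynomial of degree at most $r+1$.

The polynomials of degree at most $r+1$ whose derivatives lie in $I\C\{y\}$ form a vector space defined over $\Qbar$. In this space, the condition that the derivatives span $(I/\m I)\otimes\C$ is Zariski open and nonempty. It is therefore satisfied by a polynomial $f$ over $\Qbar$. Theorem~\ref{thm-B} applied to $f$ gives (ii).
\end{proof}

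\begin{proof}[Proof of Corollary~\ref{cor-retract}]
Let the germ be $B=\{g_1=\dots=g_r=0\}\subset(\C^n,0)$, with $g_i\in\Qbar[x]$. Put $f=\sum_iy_ig_i(x)$. Then
\[
\Crit(f)=\Bigl\{g_1=\dots=g_r=0,\ \ \sum_iy_i\,dg_i=0\Bigr\}.
\]
The projection $(x,y)\mapsto x$ maps $\Crit(f)$ to $B$, and $x\mapsto(x,0)$ is a section. Now apply Theorem~\ref{thm-B}.
\end{proof}

\begin{ex}
For $f=y^{r+1}$ with $r\ge2$, we obtain a simply connected Calabi--Yau threefold whose Kuranishi space is $\operatorname{Spec}\C[y]/(y^r)$. It is rigid, but $h^1(T_Y)=1$. The generator of $H^1(Y,T_Y)$ extends to order $r-1$ and no further, so the first obstruction can appear at any order.

For $f=y_1y_2y_3$, the Kuranishi space is the union of the three coordinate axes. For $f=y_1y_2^2$, it is a line with an embedded point.

When $f$ has $n$ variables and vanishing Hessian, Theorem~\ref{thm-A} gives $m(Y)=h^{2,1}(Y)=n$. So the second hypothesis of Theorem~\ref{thm-WX} fails for all these threefolds, while the first holds because $H^{3,1}_{\bar\p}(Y)=0$.
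\end{ex}

\begin{ex}
The algebra $\C[y_1,y_2]/(y_1,y_2)^2$ is not a complete intersection, so it is not a Milnor algebra. By Corollary~\ref{cor-rigid}, it is not the Kuranishi algebra of any Calabi--Yau threefold. By Corollary~\ref{cor-retract}, it is nevertheless a retract of one.
\end{ex}

\end{document}
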